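\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb H}
\newcommand{\bdry}{\partial_\infty}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\begin{document}
\title[Mostow rigidity with CAT$(-1)$ targets]
{Mostow Rigidity for Recurrent Manifolds and CAT$(-1)$ Targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a rank-one locally symmetric manifold of dimension $n\geq3$ whose
fundamental group acts on a proper CAT$(-1)$ space. We allow any action when
$M$ is compact, and any action admitting an equivariant quasi-isometric
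embedding when $M$ has no Green function. We prove that the critical exponent
of the action is at least the volume entropy of the symmetric space, with
equality only if the symmetric space embeds equivariantly and isometrically.
For Riemannian targets, equality forces the harmonic lift to satisfy
$|du|^2\equiv n$. We also obtain the analogue, in every dimension $n\geq3$, of
Bishop's theorem on divergence groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $X$ is a rank-one symmetric space of noncompact type and dimension
$n\geq3$, scaled to have maximal sectional curvature $-1$. Its volume entropy
is denoted by $Q$. Thus $Q=n-1$, $n$, $n+2$ or $22$ in the real, complex,
quaternionic or octonionic case. Let $\Gamma<\Isom(X)$ be discrete and
torsion-free, and put $M:=\Gamma\backslash X$. Let $Y$ be a proper CAT$(-1)$
space and $\rho:\Gamma\to\Isom(Y)$ a homomorphism. Given base points $o\in X$
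and $y_0\in Y$, write
\[
|\gamma|:=d(o,\gamma o),\qquad \|\gamma\|:=d(y_0,\rho(\gamma)y_0),
\]
and define the critical exponent
\[
\delta(\rho):=\inf\Bigl\{s>0:\sum_{\gamma\in\Gamma}e^{-s\|\gamma\|}<\infty\Bigr\}
\in[0,\infty].
\]

Suppose first that $X=Y=\HH^n$ and that $\rho$ is an isomorphism between
cocompact lattices. Mostow \cite{Mostow} showed that $\rho$ is induced by an
isometry. Xu \cite[Theorem~1.1]{Xu} recently reproved this by showing that the
equivariant harmonic map satisfies $|du|^2\equiv n$. In that setting
$\delta(\rho)=Q$ holds automatically. We show that this equality is all that is
needed from the target, and that compactness of $M$ can be relaxed to
recurrence.

For compact $M$ and \emph{convex cocompact} $\rho$, Bourdon \cite{Bourdon96}
proved that $\delta(\rho)\geq Q$, with equality only if $X$ embeds
equivariantly and isometrically in $Y$. Related results are due to Bowen
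\cite{Bowen}, Hamenst\"adt \cite{Hamenstadt}, Yue \cite{Yue} and
Besson--Courtois--Gallot \cite{BCG}, and in finite volume to
Peign\'e--Sambusetti \cite{PS}.

Less is known in infinite volume. We call $M$ \emph{recurrent} if it has no
positive Green function. Examples are the manifolds of finite volume, the
$\mathbb Z$- and $\mathbb Z^2$-covers of compact manifolds \cite{LS}, and tame
hyperbolic $3$-manifolds with limit set $\mathbb S^2$ \cite{Canary}. For
recurrent hyperbolic \emph{surfaces}, Bishop \cite{Bishop} proved that the
limit set of a quasi-Fuchsian deformation is a circle or has Hausdorff
dimension greater than $1$. We have found no counterpart of his theorem for
general recurrent manifolds of higher dimension.

\begin{theorem}\label{thm:main}
Assume one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $M$ is compact, and $\rho$ is arbitrary;
\item $M$ is recurrent, and there is a $\rho$-equivariant quasi-isometric
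embedding $f:X\to Y$.
\end{enumerate}
Then $\delta(\rho)\geq Q$. Equality holds if and only if there is a
$\rho$-equivariant isometric embedding $X\to Y$. In case \textup{(b)}, equality
implies that this embedding can be taken at bounded distance from $f$.
\end{theorem}

\begin{corollary}[Sharp energy identity]\label{cor:harmonic}
Assume \textup{(a)} or \textup{(b)}. Let $Y$ be a Hadamard manifold of any
dimension with sectional curvature at most $-1$, and suppose that
$\delta(\rho)\leq Q$. Then there is exactly one $\rho$-equivariant harmonic map
$u:X\to Y$, required in case \textup{(b)} to lie at bounded distance from $f$.
It satisfies
\[
|du|^2\equiv n,\qquad u^*g_Y=g_X,\qquad \nabla du=0.
\]
\end{corollary}

Xu's theorem is the special case of two compact real hyperbolic $n$-manifolds.

\begin{corollary}\label{cor:bowen}
Let $M$ be recurrent.
\begin{enumerate}[label=\textup{(\roman*)}]
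\item Under \textup{(b)}, the limit set of $\rho(\Gamma)$ either bounds an
isometric copy of $X$ or has Hausdorff dimension greater than $Q$ in the visual
metric. For $X=\HH^n$ and $Y=\HH^m$, it is a round $(n-1)$-sphere or has
dimension greater than $n-1$.
\item Let $\hat g$ be a Riemannian metric on $M$ that is bi-Lipschitz to the
locally symmetric metric and has sectional curvature at most $-1$. Its critical
exponent is at least $Q$, with equality only if the two metrics are isometric.
\end{enumerate}
\end{corollary}

Recurrence cannot be weakened to the condition that $\Gamma$ has critical
exponent $Q$. Proposition~\ref{prop:bending} shows that
Theorem~\ref{thm:main} already fails for suitable $\mathbb Z^3$-covers of
compact hyperbolic manifolds.

The main obstruction in case (b) is that the orbit sees only the conical limit
set. The remaining part of $\bdry X$ is a null set, but the boundary map of $f$
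need not be absolutely continuous, so its image may be large. A lower bound for
the dimension of the limit set therefore says nothing directly about
$\delta(\rho)$. The following estimate overcomes this difficulty.

\begin{theorem}\label{thm:mixed}
Under hypothesis \textup{(b)},
\[
\sum_{\gamma\in\Gamma}e^{-(Q-1)|\gamma|-\|\gamma\|}=\infty.
\]
\end{theorem}

For the identity representation this series has critical exponent exactly one,
in the sense that raising either coefficient makes it converge.

To prove Theorem~\ref{thm:mixed}, we take a random hyperbolic plane in $X$ with
a random ideal triangulation. We transport the triangulation to $Y$ and
straighten the resulting pleated plane. The Green function of the straightened
plane is bounded by a multiple of $e^{-d_Y}$. On the other hand, the cut-off
functions of $M$ transfer to the family of straightened planes with controlled
mean energy, so that family is recurrent. The factor $e^{-(Q-1)|\gamma|}$ is
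the order of the probability that a plane through $o$ passes near $\gamma o$.

In the equality case we then construct a measurable conformal factor for the
boundary map. In case (a) such a factor is obtained directly, as a weak limit.
Ergodicity makes the boundary map M\"obius. Unlike the argument of \cite{Xu},
ours uses no differentiability of the boundary map, and the harmonic map is
identified only at the end.

The closest earlier results beyond \cite{Bourdon96,Bishop} are the following.
Hou \cite{Hou} treats tame pinched $3$-manifolds of infinite volume, assuming
in the equality case that the limit set is Ahlfors regular.
Corollary~\ref{cor:bowen}(ii) needs no such assumption. For $Y=\HH^m$,
Kapovich \cite{Kapovich} proves a homological lower bound for the critical
exponent and settles equality for geometrically finite groups.
Das--Simmons--Urba\'nski \cite{DSU} assume instead that the nonconical limit
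set is null for the Hausdorff measure of dimension $\delta(\rho)$. For real
hyperbolic $M$ and Riemannian $Y$, case (a) overlaps with
\cite{BCG,Kapovich}. Its content is the removal of convex cocompactness from
Bourdon's theorem. When $X=Y=\HH^n$, case (b) is contained in Sullivan's
rigidity theorem \cite{Sullivan81}, which applies to a larger class of groups.

Several ingredients come from earlier work. Averaging over a family of circles
at infinity is Pansu's method \cite{Pansu}, as used in \cite{Bourdon96}.
Pleated surfaces go back to Thurston. Their use for dominating a representation
by a Fuchsian one appears in \cite{GKW,GuptaSu}; see also \cite{DT,MB}. Bishop's
proof also relies on recurrence of a surface spanning the limit set.
Proposition~\ref{prop:criterion} is Sullivan's measurable rigidity argument
\cite{Sullivan82} combined with Bourdon's extension theorem.
Proposition~\ref{prop:factor-b} is a form of the strict convexity theorem of
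Blayac--Canary--Zhu--Zimmer \cite{BCZZ}, for which we give a direct proof.

\section{A boundary criterion for isometric embeddings}

The letter $C$ denotes positive constants that depend only on the fixed data
and may change from line to line. We write $(a\mid b)_x$ for the Gromov product
and
\[
\beta_\xi(x,x'):=\lim_{z\to\xi}\bigl(d(x,z)-d(x',z)\bigr)
\]
for the Busemann cocycle. Let $r_\xi$ be the ray from $o$ to $\xi\in\bdry X$,
and let $\sigma$ be the visual probability measure at $o$. Then
\begin{equation}\label{eq:sigma}
\frac{d\gamma_*\sigma}{d\sigma}(\xi)=e^{-Q\beta_\xi(\gamma o,o)}.
\end{equation}

We use the following known facts.

\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=3em]
\item In a proper CAT$(-1)$ space, Gromov products extend continuously to the
boundary, and
\[
e^{-(a\mid b)_x}\leq e^{-(a\mid a')_x}+e^{-(a'\mid b)_x}
\]
for interior and boundary points \cite{Bourdon95,NS}. The visual metrics
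$\varrho_x:=e^{-(\cdot\mid\cdot)_x}$ satisfy
\[
\varrho_{x'}(\xi,\eta)^2=\varrho_x(\xi,\eta)^2\,
e^{-\beta_\xi(x',x)-\beta_\eta(x',x)}.
\]
The distance between two rays to $\xi$ that start on a common horosphere about
$\xi$ tends to zero.

\item A quasi-isometric embedding $f:X\to Y$ induces a topological embedding of
the boundaries. It maps each geodesic to within a uniform Hausdorff distance of
the geodesic with the corresponding endpoints. The set of points within $R$ of
all three sides of an ideal triangle has diameter bounded in terms of $R$
\cite[Chapter~III.H]{BH}. Consequently, two quasi-isometric embeddings of $X$
with the same boundary map are at bounded distance.

\item $M$ is recurrent if and only if, for every compact $K\subset M$, there
are functions $\chi\in C_c^\infty(M)$ equal to $1$ on $K$ with
$\int_M|\nabla\chi|^2$ arbitrarily small. In that case bounded subharmonic
functions are constant \cite{Grigoryan}. The Green function of $X$ decays like
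$e^{-Qd}$, so recurrence is also equivalent to $\sum e^{-Q|\gamma|}=\infty$.
By the Hopf--Tsuji--Sullivan theorem \cite{Roblin}, $\Gamma$ is then ergodic
for $\sigma\otimes\sigma$ and for $\sigma$, and its limit set is $\bdry X$.

\item Suppose that $\rho$ is proper, $\rho(\Gamma)$ is nonelementary, and
$\delta:=\delta(\rho)<\infty$. Then the limit set carries a probability measure
$\nu$ with
$\frac{d\rho(\gamma)_*\nu}{d\nu}(\zeta)=e^{-\delta\beta_\zeta(\rho(\gamma)y_0,y_0)}$,
and $\#\{\gamma:\|\gamma\|\leq r\}\leq Ce^{\delta r}$ \cite{Roblin}. The
Hausdorff dimension of the limit set is at least $\delta(\rho)$; this does not
require $\delta(\rho)<\infty$ \cite{BJ,Paulin}.

\item Every embedding $\bdry X\to\bdry Y$ that preserves the cross-ratios of
the visual metrics is the boundary map of an isometric embedding $X\to Y$
\cite{Bourdon96}.
\end{enumerate}

\begin{definition}
Let $\phi:\bdry X\to\bdry Y$ be a Borel map that is $\rho$-equivariant almost
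everywhere. A \emph{conformal factor} for $\phi$ is a Borel function
$\lambda:\bdry X\to[0,\infty)$, not almost everywhere zero, such that
\begin{equation}\label{eq:factor}
\lambda(\gamma^{-1}\xi)\,e^{-\beta_\xi(\gamma o,o)}
=\lambda(\xi)\,e^{-\beta_{\phi(\xi)}(\rho(\gamma)y_0,y_0)}
\end{equation}
for every $\gamma\in\Gamma$ and $\sigma$-almost every $\xi$.
\end{definition}

\begin{proposition}\label{prop:criterion}
Let $M$ be recurrent. If $\phi$ has a conformal factor and is not almost
everywhere constant, then $\phi$ agrees almost everywhere with the boundary map
of a $\rho$-equivariant isometric embedding.
\end{proposition}

\begin{proof}
\textbf{Step (1).} By ergodicity, $\lambda>0$ almost everywhere. By
\eqref{eq:factor} and (F1), the function
\[
\frac{\varrho_{y_0}(\phi\xi,\phi\eta)^2}
{\lambda(\xi)\lambda(\eta)\varrho_o(\xi,\eta)^2}
\]
is $\Gamma$-invariant. By (F3) it is constant almost everywhere, and the
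constant is positive because $\phi$ is not constant. After rescaling $\lambda$,
\begin{equation}\label{eq:gmv}
\varrho_{y_0}(\phi\xi,\phi\eta)^2=\lambda(\xi)\lambda(\eta)\varrho_o(\xi,\eta)^2
\qquad\text{for almost every }(\xi,\eta).
\end{equation}

\textbf{Step (2).} Call $\xi$ good if $\lambda(\xi)>0$ and \eqref{eq:gmv} holds
for almost every $\eta$. Fix two distinct good points $\xi_1,\xi_2$. Since
$\varrho_{y_0}\leq1$, using \eqref{eq:gmv} at these two points gives
$\lambda\leq C$ almost everywhere.

Let $\xi,\xi'$ be good points at which $\lambda\leq C$. Apply the triangle
inequality through $\phi(\eta)$, with generic $\eta$ tending to $\xi$. This
gives $\varrho_{y_0}(\phi\xi,\phi\xi')\leq C\varrho_o(\xi,\xi')$. Hence $\phi$
has a continuous representative, which is equivariant everywhere.

Solving \eqref{eq:gmv} for $\lambda(\eta)$ with $\xi=\xi_1$ and $\xi=\xi_2$
shows that $\lambda$ also has a continuous representative. So \eqref{eq:gmv}
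holds for all pairs. A zero of $\lambda$ would make $\phi$ constant. Therefore
$\lambda>0$, and $\phi$ is injective and preserves cross-ratios.

By (F5), $\phi$ is the boundary map of an isometric embedding $u$. Every point
of $X$ is the only intersection point of two complete geodesics, so $u$ is
determined by $\phi$. It follows that $\rho(\gamma)u\gamma^{-1}=u$.
\end{proof}

\section{Straightening of pleated planes}\label{sec:pleat}

In this section and the next we assume (b). Fix $L\geq1$ with
\[
L^{-1}d(x,x')-C\leq d(fx,fx')\leq L\,d(x,x')+C.
\]
Let $\phi$ be the boundary map of $f$, and take $y_0=f(o)$. We may assume that
$f$ is Borel: make it constant on the lifts of the cells of a fine countable
Borel partition of $M$, which changes it by a bounded amount.

Let $\mathcal F$ be the space of isometric embeddings $\iota:\HH^2\to X$. These
correspond to the orthonormal $2$-frames spanning a plane of curvature $-1$.
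The group $\Isom(X)$ acts transitively on $\mathcal F$ with compact
stabilizers, so $\mathcal F$ has an invariant Radon measure $m$, unique up to
scale. Precomposition by $\Isom(\HH^2)$ commutes with this action and hence
scales $m$ by a character. That character is trivial, since $\Isom(\HH^2)$ is
generated by involutions.

Put $\Omega:=\Gamma\backslash\mathcal F$, with the quotient measure, also
denoted by $m$. We normalize $m$ so that
\begin{equation}\label{eq:marginal}
\int_\Omega\Theta(\iota p)\dd m(\iota)=\int_M\Theta
\end{equation}
for every $p\in\HH^2$ and every $\Gamma$-invariant Borel function $\Theta\geq0$
on $X$.

Fix an ideal triangle $T\subset\HH^2$ with center $c$, vertices $v_1,v_2,v_3$
and sides $e_1,e_2,e_3$. Its inradius is $\frac12\log3\in(\frac12,1)$. Write
$\partial T:=e_1\cup e_2\cup e_3$. The reflections $s_i$ in the sides generate
a group $W\cong\mathbb Z_2*\mathbb Z_2*\mathbb Z_2$. The triangles $wT$,
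$w\in W$, form a locally finite tiling of $\HH^2$.

\begin{lemma}\label{lem:triangle}
To each triple of distinct points $\zeta_1,\zeta_2,\zeta_3\in\bdry Y$ one can
assign a map $F:\partial T\to Y$ that is $1$-Lipschitz for the distance of
$\HH^2$ and sends each oriented side $(v_iv_j)$ isometrically onto
$(\zeta_i\zeta_j)$. The assignment is continuous and $\Isom(Y)$-equivariant.
\end{lemma}

\begin{proof}
Let $\{i,j,k\}=\{1,2,3\}$. As $p$ moves along $(\zeta_i\zeta_j)$, the function
$(\zeta_i\mid\zeta_k)_p-(\zeta_j\mid\zeta_k)_p$ changes with unit speed, by
(F1). Mark its unique zero. Mark the sides of $T$ in the same way, and let $F$
match the marked points. Continuity and equivariance are clear.

Choose $y_i\in Y$ tending to $\zeta_i$. For the triangle $y_1y_2y_3$, the same
rule marks the points that correspond to the tangency points of the incircle of
the comparison triangle. The sides and marked points converge to those of
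$\zeta_1\zeta_2\zeta_3$. The distances from the vertices to the marked points
tend to infinity, so the comparison triangles, suitably placed, converge to
$T$. The CAT$(-1)$ inequality passes to the limit.
\end{proof}

For $\iota\in\mathcal F$, let $F_\iota$ be the map given by
Lemma~\ref{lem:triangle} for the triple $\zeta_i=\phi(\iota v_i)$. Extend it to
$T$ by composing with a fixed Borel retraction $T\to\partial T$ that moves
points by at most $1$. Then $F_{\gamma\iota}=\rho(\gamma)F_\iota$.

Since $s_i$ fixes $e_i$, the maps $F_\iota$ and $F_{\iota s_i}$ parametrize the
same oriented geodesic on $e_i$. So there is a unique translation $a_i(\iota)$
of $\HH^2$ along $e_i$ such that
\begin{equation}\label{eq:shear}
F_{\iota s_i}=F_\iota\circ a_i(\iota)\qquad\text{on }e_i.
\end{equation}
We have $a_i(\iota s_i)=a_i(\iota)^{-1}$, and $a_i(\iota)$ commutes with $s_i$.
Since $W$ is a free product, the rules
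\begin{equation}\label{eq:cocycle}
g(\iota,s_i):=a_i(\iota)s_i,\qquad g(\iota,ww')=g(\iota,w)\,g(\iota w,w')
\end{equation}
define a continuous cocycle $g:\Omega\times W\to\Isom(\HH^2)$.

The triangles $g(\iota,w)T$ and $g(\iota,ws_i)T$ lie on opposite sides of a
common edge. Hence every finite subtree of the Cayley tree of $W$ gives a convex
ideal polygon. The triangles $g(\iota,w)T$ therefore have disjoint interiors,
and their union $P_\iota$ is open and convex. We call $P_\iota$ the
\emph{straightened plane}.

\begin{proposition}\label{prop:straight}
For every $\iota$ we have $P_\iota=\HH^2$, and
\begin{equation}\label{eq:domination}
d\bigl(f(\iota c),f(\iota wc)\bigr)\leq d\bigl(c,g(\iota,w)c\bigr)+C
\qquad(w\in W).
\end{equation}
Moreover, there is a $\Gamma$-equivariant Borel map
$x:\mathcal F\times T\to X$ such that, for all $z,z'\in T$ and $w\in W$,
\begin{align}
d\bigl(\iota c,x(\iota,z)\bigr)&\leq L\,d(c,z)+C,\label{eq:depth}\\
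d\bigl(x(\iota,z),x(\iota w,z')\bigr)&\leq L\,d\bigl(z,g(\iota,w)z'\bigr)+C,
\label{eq:coarse}
\end{align}
and, for every $\Gamma$-invariant Borel function $\Theta\geq0$,
\begin{equation}\label{eq:transfer}
\int_\Omega\int_T\Theta\bigl(x(\iota,z)\bigr)\dd z\dd m(\iota)\leq C\int_M\Theta.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step (1).} By \eqref{eq:shear}, the formula
$g(\iota,w)z\mapsto F_{\iota w}(z)$, for $z\in\partial T$, defines a
single-valued map on the union of all edges of $P_\iota$. A geodesic segment
between two points of this union splits into finitely many pieces, each joining
two boundary points of one triangle. By Lemma~\ref{lem:triangle}, the map is
$1$-Lipschitz. Thus
\begin{equation}\label{eq:short}
d\bigl(F_\iota(z),F_{\iota w}(z')\bigr)\leq d\bigl(z,g(\iota,w)z'\bigr)+2
\qquad(z,z'\in T).
\end{equation}

By (F2), $f(\iota e_i)$ and $F_\iota(e_i)$ are at uniformly bounded Hausdorff
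distance. So both $f(\iota c)$ and $F_\iota(c)$ are uniformly close to all three
sides $F_\iota(e_i)$, and
\begin{equation}\label{eq:center}
d\bigl(f(\iota c),F_\iota(c)\bigr)\leq C.
\end{equation}
Applying this to $\iota$ and $\iota w$ and using \eqref{eq:short} gives
\eqref{eq:domination}.

\textbf{Step (2).} Enumerate a maximal $1$-separated subset
$\mathcal N\subset T$. By (F2), there is $R$ such that every $F_\iota(z)$ is
within $R$ of some $f(\iota p)$ with $p\in\mathcal N$. Let $p(\iota,z)$ be the
first such $p$, and set
\[
x(\iota,z):=\iota\bigl(p(\iota,z)\bigr).
\]
The function $p(\iota,z)$ is Borel and $\Gamma$-invariant. The lower
quasi-isometry bound for $f$, together with \eqref{eq:short} and
\eqref{eq:center}, gives \eqref{eq:depth} and \eqref{eq:coarse}.

The part of $T$ outside $B(c,t)$ has area at most $Ce^{-t}$. Hence
\eqref{eq:depth} gives
\[
\operatorname{area}\{z\in T:p(\iota,z)=p\}\leq Ce^{-d(c,p)/L}
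\]
uniformly in $\iota$. By \eqref{eq:marginal}, the left side of
\eqref{eq:transfer} is at most
\[
C\sum_{p\in\mathcal N}e^{-d(c,p)/L}\int_M\Theta.
\]
The sum converges: $T$ lies within bounded distance of three rays, so
$\mathcal N$ has linear growth. This proves \eqref{eq:transfer}.

\textbf{Step (3).} Suppose that $g(\iota,w)z'\in B(c,r)$ for some $z'\in T$.
The point $x(\iota w,z')$ lies in $\iota(wT)$. By \eqref{eq:depth} and
\eqref{eq:coarse}, the tile $wT$ meets $B(c,Lr+C)$. This is possible for only
finitely many $w$. The family $\{g(\iota,w)T\}$ is therefore locally finite in
$\HH^2$, so $P_\iota$ is closed. Being also open, it is all of $\HH^2$.
\end{proof}

\section{Divergence of the mixed series}

Let $A_0$ be the operator of averaging over unit balls of $\HH^2$, and let
$k(z,z')$ be its kernel.

\begin{lemma}\label{lem:green}
For all $y,z\in\HH^2$,
\[
\sum_{j\geq0}\bigl(A_0^j\one_{B(y,1/2)}\bigr)(z)\leq Ce^{-d(y,z)}.
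\]
\end{lemma}

\begin{proof}
The function $h:=\min\{1,-\log\tanh(d(y,\cdot)/2)\}$ is continuous and
superharmonic, and $h\leq Ce^{-d(y,\cdot)}$. It equals $1$ exactly on a closed
ball about $y$ whose radius lies between $\frac12$ and $1$. So $h-A_0h$ is
nonnegative everywhere and positive on $\overline{B(y,1/2)}$. That is,
$\one_{B(y,1/2)}\leq C(h-A_0h)$. Apply $A_0^j$ and sum the telescoping series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
\textbf{Step (1).} Give $Z:=\Omega\times T$ the product of $m$ and area. A
function $\psi$ on $Z$ determines functions $\psi_\iota$ on $\HH^2$, defined
off the edges by
\[
\psi_\iota\bigl(g(\iota,w)z\bigr):=\psi(\iota w,z).
\]
Define
\[
A\psi(\iota,z):=(A_0\psi_\iota)(z)
=\sum_{w\in W}\int_Tk\bigl(z,g(\iota,w)z'\bigr)\,\psi(\iota w,z')\dd z'.
\]
By \eqref{eq:cocycle}, $(A\psi)_\iota=A_0\psi_\iota$. Since $P_\iota=\HH^2$, we
have $A1=1$.

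The substitution $(\iota,w,z,z')\mapsto(\iota w,w^{-1},z',z)$ preserves the
measure. It also preserves $k(z,g(\iota,w)z')$, because
$g(\iota w,w^{-1})=g(\iota,w)^{-1}$. Thus $A$ is a symmetric Markov operator,
and in particular a self-adjoint contraction of $L^2(Z)$. For
$\theta\in L^2(Z)$,
\begin{equation}\label{eq:dirichlet}
\langle\theta,(I-A)\theta\rangle
=\frac12\int_Z\sum_w\int_Tk\bigl(z,g(\iota,w)z'\bigr)
\bigl|\theta(\iota,z)-\theta(\iota w,z')\bigr|^2\dd z'\dd z\dd m.
\end{equation}

\textbf{Step (2).} Put $K:=\Gamma B(o,1)$ and
\[
E:=\{(\iota,z)\in Z:\iota c\in K,\ z\in B(c,1/2)\}.
\]
The measure $|E|$ is finite and positive. We claim that
\begin{equation}\label{eq:recurrent}
\mathcal G:=\sum_{j\geq0}\langle\one_E,A^j\one_E\rangle=\infty.
\end{equation}

Let $\chi\in C_c^\infty(M)$, viewed also as a function on $X$. Let
$\bar\chi(x)$ be its mean over $B(x,1)\subset X$, and put
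\[
\theta(\iota,z):=\bar\chi\bigl(x(\iota,z)\bigr).
\]
Then $\theta\in L^2(Z)$ by \eqref{eq:transfer}. By \eqref{eq:depth},
$\theta=1$ on $E$ provided that $\chi=1$ on a certain fixed compact subset of
$M$. We assume this.

By \eqref{eq:coarse}, there is a constant $D$ such that
$d(x(\iota,z),x(\iota w,z'))\leq D$ whenever the kernel in
\eqref{eq:dirichlet} is nonzero. For $d(x,x')\leq D$, the Poincar\'e inequality
on a ball of $X$ gives
\[
|\bar\chi(x)-\bar\chi(x')|^2\leq C\,\Theta(x),\qquad
\Theta(x):=\int_{B(x,D+1)}|\nabla\chi|^2.
\]
Unfolding gives
$\int_M\Theta=\operatorname{vol}B(o,D+1)\int_M|\nabla\chi|^2$. So
\eqref{eq:dirichlet} and \eqref{eq:transfer} yield
\[
\langle\theta,(I-A)\theta\rangle\leq C\int_M|\nabla\chi|^2.
\]

For $0<t<1$, the Cauchy--Schwarz inequality for the positive operator $I-tA$
gives
\[
|E|^2=\langle\one_E,\theta\rangle^2
\leq\langle\one_E,(I-tA)^{-1}\one_E\rangle\,\langle\theta,(I-tA)\theta\rangle.
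\]
The first factor on the right is at most $\mathcal G$. If $\mathcal G$ were
finite, letting $t\to1$ would give $|E|^2\leq C\mathcal G\int_M|\nabla\chi|^2$
for all such $\chi$. This contradicts (F3), and \eqref{eq:recurrent} follows.

\textbf{Step (3).} We have
\[
(\one_E)_\iota=\sum_w\one_K(\iota wc)\,\one_{B(g(\iota,w)c,\,1/2)}.
\]
Lemma~\ref{lem:green} and \eqref{eq:domination} therefore give
\begin{align*}
\mathcal G
&\leq C\sum_w\int_\Omega\one_K(\iota c)\,\one_K(\iota wc)\,
e^{-d(f(\iota c),f(\iota wc))}\dd m(\iota)\\
&\leq C\sum_{\gamma\in\Gamma}e^{-\|\gamma\|}\sum_w
m\bigl\{\iota\in\mathcal F:\iota c\in B(o,1),\ \iota wc\in B(\gamma o,1)\bigr\}.
\end{align*}

Put $r:=d(c,wc)$. The last set is empty unless $\bigl|r-|\gamma|\bigr|\leq2$.
Conditionally on $\iota c$, the point $\iota wc$ is uniformly distributed on the
sphere of radius $r$ about $\iota c$ in $X$. The proportion of that sphere
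lying in a unit ball is at most $Ce^{-Qr}$. So each set has measure at most
$Ce^{-Q|\gamma|}$.

The balls $B(wc,1/2)\subset\HH^2$ are disjoint, so at most $Ce^{|\gamma|}$
elements $w$ contribute for a given $\gamma$. Hence
\[
\mathcal G\leq C\sum_\gamma e^{-(Q-1)|\gamma|-\|\gamma\|},
\]
and \eqref{eq:recurrent} completes the proof.
\end{proof}

\section{Existence of a conformal factor}

We treat the two hypotheses of Theorem~\ref{thm:main} separately.

\begin{proposition}\label{prop:factor-b}
Assume \textup{(b)} and $\delta(\rho)=Q$. Then the boundary map $\phi$ of $f$
has a conformal factor.
\end{proposition}

\begin{proof}
The action $\rho$ is proper, and its limit set is $\phi(\bdry X)$. Pull back the
measure of (F4) to a probability measure $\nu$ on $\bdry X$. Then
\begin{equation}\label{eq:nu}
\frac{d\gamma_*\nu}{d\nu}(\xi)=e^{-Q\beta_{\phi(\xi)}(\rho(\gamma)y_0,y_0)}.
\end{equation}
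Let $J\sigma$ be the absolutely continuous part of $\nu$. Taking absolutely
continuous parts in \eqref{eq:nu} and using \eqref{eq:sigma} shows that
$\lambda:=J^{1/Q}$ satisfies \eqref{eq:factor}.

It remains to exclude $\nu\perp\sigma$. Assume this, and put
\[
\omega(\gamma):=e^{-(Q-1)|\gamma|-\|\gamma\|}.
\]
We will show that $\sum\omega(\gamma)<\infty$, contrary to
Theorem~\ref{thm:mixed}.

\textbf{Step (1).} Let $S(\gamma)$ be the set of $\xi$ for which $r_\xi$ meets
$B(\gamma o,R)$. The complement of $\gamma^{-1}S(\gamma)$ has visual diameter at
most $Ce^{-R}$. Neither $\sigma$ nor $\nu$ is a point mass, since $\Gamma$ has
no fixed point in $\bdry X$. We can therefore fix $R$ so that both measures of
$\gamma^{-1}S(\gamma)$ are bounded below uniformly in $\gamma$.

Now \eqref{eq:sigma} and \eqref{eq:nu} give the usual shadow bounds
$e^{-Q|\gamma|}\leq C\sigma(S(\gamma))$ and
$e^{-Q\|\gamma\|}\leq C\nu(S(\gamma))$. Hence
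\begin{equation}\label{eq:shadow}
\omega(\gamma)\leq C\,\sigma(S(\gamma))^{1-1/Q}\,\nu(S(\gamma))^{1/Q}.
\end{equation}

\textbf{Step (2).} We measure the time that a geodesic spends near the orbit.
Set
\[
\psi(x):=\min\bigl\{1,\max\{0,R+2-d(x,\Gamma o)\}\bigr\},\qquad
\tau(x,x'):=\int_{[x,x']}\psi,
\]
and $\tau(\gamma):=\tau(o,\gamma o)\leq|\gamma|$. The function $\psi$ is
$1$-Lipschitz and $\Gamma$-invariant. Two segments with one common endpoint,
whose other endpoints are a bounded distance apart, approach each other
exponentially fast toward the common endpoint. So there is a constant $b$ such
that moving one endpoint by at most $R+2$ changes $\tau(x,x')$ by at most $b$.

Let $I$ be an interval of length $\ell$. We claim that the shadows $S(\gamma)$
with $\tau(\gamma)\in I$ have multiplicity bounded in terms of $\ell$.

Fix $\xi$. For each such shadow containing $\xi$, choose $t_\gamma$ with
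$d(r_\xi(t_\gamma),\gamma o)<R$. Then $\tau(o,r_\xi(t_\gamma))$ is within $b$
of $I$, and $\psi\circ r_\xi=1$ on $[t_\gamma,t_\gamma+1]$. A $1$-separated set
of times $t_\gamma$ therefore has at most $\ell+2b+1$ elements. For each
element of a maximal such set, only boundedly many $\gamma$ have $t_\gamma$
within $1$ of it, by discreteness of $\Gamma$. This proves the claim.

By \eqref{eq:shadow} and H\"older's inequality,
\[
U(t):=\sum_{\tau(\gamma)\leq t}\omega(\gamma)<\infty\qquad\text{for every }t.
\]

\textbf{Step (3).} Put $V(j):=\sum_{|\tau(\gamma)-j|\leq b}\omega(\gamma)$. We
show that $V(j)\to0$ as $j\to\infty$.

Given $\varepsilon>0$, singularity provides disjoint compact sets $K_1,K_2$ with
$\sigma(K_1)>1-\varepsilon$ and $\nu(K_2)>1-\varepsilon$. The elements occurring
in $V(j)$ satisfy $|\gamma|\geq j-b$. For large $j$ their shadows are so small
that each misses $K_1$ or $K_2$. Apply \eqref{eq:shadow}, H\"older's inequality
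and bounded multiplicity to these two subfamilies. We obtain
\[
V(j)\leq C\bigl(\varepsilon^{1-1/Q}+\varepsilon^{1/Q}\bigr).
\]
Since $Q>1$, this proves that $V(j)\to0$.

\textbf{Step (4).} Let $j\geq b$ and $\tau(\gamma)>j$. Let $z$ be the first
point of $[o,\gamma o]$ with $\tau(o,z)=j$. It lies in the support of $\psi$,
so $d(z,\alpha o)\leq R+2$ for some $\alpha\in\Gamma$. Write
$\gamma=\alpha\alpha'$. Then
\[
|\tau(\alpha)-j|\leq b,\qquad \tau(\alpha')\leq\tau(\gamma)-j+b\leq\tau(\gamma).
\]
Also $|\alpha|+|\alpha'|\leq|\gamma|+C$, and (F2) gives
$\|\alpha\|+\|\alpha'\|\leq\|\gamma\|+C$. Hence
$\omega(\gamma)\leq C_1\omega(\alpha)\omega(\alpha')$, with $C_1$ independent of
$j$. Summing over $\gamma$,
\[
U(t)\leq U(j)+C_1V(j)U(t)\qquad\text{for all }t.
\]
Choose $j$ with $C_1V(j)\leq\frac12$. Then $U(t)\leq2U(j)$ for all $t$, which is
the desired contradiction.
\end{proof}

In the compact case no boundary map is given, and we construct it together with
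its conformal factor.

\begin{proposition}\label{prop:factor-a}
Let $M$ be compact and $\delta(\rho)\leq Q$. For a suitable choice of base
points, there is an equivariant Borel map $\phi:\bdry X\to\bdry Y$ that is not
almost everywhere constant and has a conformal factor.
\end{proposition}

\begin{proof}
\textbf{Step (1).} Since $\delta(\rho)<\infty$, the action is proper. We claim
that it has no finite orbit in $\bdry Y$.

Otherwise a finite-index subgroup of $\Gamma$ fixes a point $\zeta$. Its
commutator subgroup preserves the horospheres about $\zeta$ and contains a free
group of rank two. By (F1), the two generators move some point $y$ on a ray to
$\zeta$ by less than any given $\varepsilon$. At least $3^j$ elements then move
$y$ by at most $j\varepsilon$, for every $j$. The critical exponent does not
depend on the base point, so $\delta(\rho)\geq\varepsilon^{-1}\log3$. This is
impossible for small $\varepsilon$, which proves the claim.

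Thus $\rho(\Gamma)$ is nonelementary, and (F4) gives
$\#\{\gamma:\|\gamma\|\leq r\}\leq Ce^{Qr}$.

Triangulate $M$ and extend over successive skeleta by geodesic coning. This
produces an equivariant Lipschitz map $f:X\to Y$. Take $y_0=f(o)$, and define
\[
\lambda_t(\xi):=\exp\bigl(t-d(y_0,f(r_\xi(t)))\bigr).
\]
We use polar coordinates, then cocompactness, then the bound
$\|\gamma\|\leq C|\gamma|$, and finally the counting estimate. For $s\geq2$ this
gives
\begin{equation}\label{eq:LQ}
\int_1^s\!\!\int\lambda_t^Q\dd\sigma\dd t
\leq C\int_{B(o,s)}e^{-Qd(y_0,fx)}\dd x
\leq C\sum_{\|\gamma\|\leq Cs}e^{-Q\|\gamma\|}\leq Cs.
\end{equation}

\textbf{Step (2).} Let $q:[a,a']\to X$ be a unit-speed curve with
$a'-a\geq1$. Cut it into pieces with lengths in $[1,2]$ and apply the triangle
inequality of (F1). Since $f$ is Lipschitz, we obtain
\begin{equation}\label{eq:curve}
e^{-(fq(a)\mid fq(a'))_{y_0}}\leq C\int_a^{a'}e^{-d(y_0,fq(t))}\dd t.
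\end{equation}

By \eqref{eq:LQ}, $\int_1^\infty e^{-t}\lambda_t(\xi)\dd t$ is finite for
almost every $\xi$. For such $\xi$, \eqref{eq:curve} shows that $f(r_\xi(t))$
converges to a point $\phi(\xi)\in\bdry Y$. Asymptotic rays have images at
bounded distance. So $\phi$ is independent of $o$ and is equivariant. By
Step~(1), it is not almost everywhere constant.

The Liouville measure is equivalent to $\sigma\otimes\sigma\otimes dt$ in Hopf
coordinates. By Fubini's theorem, we may therefore choose $o$ so that
$\phi(\xi)\neq\phi(\xi^-)$ on a set of positive measure. Here $\xi^-$ is the
antipode of $\xi$ as seen from $o$.

In each plane $\iota\in\mathcal F$ with $\iota c=o$, apply \eqref{eq:curve} to
the image of a fixed half-circle of radius $t\geq1$ about $c$. Its length is
$\pi\sinh t$. Averaging over these planes gives
\[
\int e^{-(fr_\xi(t)\mid fr_{\xi^-}(t))_{y_0}}\dd\sigma(\xi)
\leq C\int\lambda_t\dd\sigma.
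\]
The left side tends to $\int\varrho_{y_0}(\phi\xi,\phi\xi^-)\dd\sigma>0$. Hence
\begin{equation}\label{eq:L1}
\liminf_{t\to\infty}\int\lambda_t\dd\sigma>0.
\end{equation}

\textbf{Step (3).} By \eqref{eq:LQ} and Jensen's inequality, the means
\[
\Lambda_s:=\frac1s\int_1^s\lambda_t\dd t
\]
are bounded in $L^Q(\sigma)$. Since $Q>1$, they have a weak limit
$\lambda\geq0$ along some sequence $s\to\infty$. By \eqref{eq:L1},
$\lambda\neq0$.

Fix $\gamma$, and put $b(\xi):=\beta_\xi(\gamma o,o)$ and
$b'(\xi):=\beta_{\phi(\xi)}(\rho(\gamma)y_0,y_0)$. Both functions are bounded.
By (F1), the distance between $\gamma r_{\gamma^{-1}\xi}(t+b(\xi))$ and
$r_\xi(t)$ tends to zero. Since $f$ is Lipschitz and equivariant, for
$t\geq|\gamma|+1$ we get
\[
\lambda_{t+b(\xi)}(\gamma^{-1}\xi)\,e^{-b(\xi)}
=\lambda_t(\xi)\bigl(e^{-b'(\xi)}+\varepsilon_t(\xi)\bigr).
\]
Here $\varepsilon_t$ is uniformly bounded and tends to zero almost everywhere.

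Integrate this identity in $t$ up to $s$ and divide by $s$. By H\"older's
inequality, \eqref{eq:LQ} and bounded convergence, the term containing
$\varepsilon_t$ tends to zero in $L^1(\sigma)$. The shift by $b(\xi)$ changes
the domain of integration by intervals of bounded length. By \eqref{eq:LQ},
these contribute $O(s^{1/Q-1})$ in $L^1(\sigma)$. Therefore
\[
e^{-b}\,\Lambda_s\circ\gamma^{-1}-e^{-b'}\Lambda_s\longrightarrow0
\qquad\text{in }L^1(\sigma).
\]
Composition with $\gamma^{-1}$ is bounded on $L^Q(\sigma)$, so we may pass to
the weak limit. The result is \eqref{eq:factor}.
\end{proof}

\section{Failure of rigidity without recurrence}

The next result is a higher-dimensional companion to the examples of
Astala--Zinsmeister \cite{AZ} for Fuchsian groups of convergence type.

\begin{proposition}\label{prop:bending}
Suppose that $M=\Gamma\backslash\HH^n$ is not recurrent and contains a compact,
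embedded, two-sided, totally geodesic hypersurface $\Sigma$. Then there is a
representation $\rho:\Gamma\to\Isom(\HH^{n+1})$ with $\delta(\rho)\leq n-1$ and
an equivariant quasi-isometric embedding $f$ whose boundary image is not a
round sphere.
\end{proposition}

\begin{proof}
\textbf{Step (1).} The lifts of $\Sigma$ are hyperplanes at mutual distance at
least some $\varepsilon_0>0$. Bend $\HH^n\subset\HH^{n+1}$ through a small angle
$\theta>0$ along all of them \cite{JM}. This gives a representation $\rho$ and
an equivariant map $f$ that is isometric on each complementary region.

Let $N(x,x')\leq1+d(x,x')/\varepsilon_0$ be the number of lifts crossed by
$[x,x']$. The image of this segment is a broken geodesic that turns by at most
$\theta$ at each crossing time $t_i$. Along it, let $r$ be the distance from
$f(x)$ and $\alpha$ the angle with the outward radial direction. Between
corners,
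\[
r'=\cos\alpha,\qquad \alpha'=-\coth r\,\sin\alpha.
\]
Thus $\alpha'\leq-\alpha/2$ as long as $\alpha\leq\pi/2$. For small $\theta$ it
follows that
\[
\alpha(t)\leq\theta\sum_{t_i\leq t}e^{-(t-t_i)/2}<\frac\pi2
\]
for all $t$. Integrating $1-r'\leq\alpha$, we obtain
\begin{equation}\label{eq:bend}
d(x,x')-2\theta N(x,x')\leq d(fx,fx')\leq d(x,x').
\end{equation}
So $f$ is a quasi-isometric embedding once $2\theta<\varepsilon_0$.

The ideal boundary of a complementary region contains an $(n-2)$-sphere and a
further point, so it spans a unique $(n-1)$-sphere. For adjacent regions, the
images of these ideal boundaries span different $(n-1)$-spheres. Hence the
boundary image of $f$ is not round.

\textbf{Step (2).} Here $Q=n-1$, and $P:=\sum e^{-Q|\gamma|}$ is finite by (F3).
Put $N(\gamma):=N(o,\gamma o)$ and $\varepsilon:=e^{2Q\theta}-1$. By
\eqref{eq:bend} and the binomial theorem,
\[
\sum_\gamma e^{-Q\|\gamma\|}
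\leq\sum_{j\geq0}\varepsilon^j\sum_\gamma\binom{N(\gamma)}je^{-Q|\gamma|}.
\]

Since $\Sigma$ is compact, every crossing point is within a fixed distance $R$
of $\Gamma o$. A choice of $j$ crossings on $[o,\gamma o]$ thus gives a
factorization $\gamma=\alpha_0\cdots\alpha_j$ with
$\sum|\alpha_i|\leq|\gamma|+2jR$. The tuple $(\alpha_i)$ determines $\gamma$,
and it determines each chosen crossing up to $1+2R/\varepsilon_0$
possibilities. So the inner sum is at most $C^jP^{j+1}$, with $C$ independent
of $\theta$. The series converges when $\theta$ is small.
\end{proof}

For example, suppose that a closed hyperbolic manifold contains three disjoint
two-sided totally geodesic hypersurfaces whose union does not separate.
Intersection numbers define a $\mathbb Z^3$-cover, to which the hypersurfaces
lift. This cover is not recurrent \cite{LS}, so Proposition~\ref{prop:bending}
applies to it. The intermediate $\mathbb Z$- and $\mathbb Z^2$-covers are rigid
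by Theorem~\ref{thm:main}.

\section{The sharp energy identity and rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step (1).} The series $\sum e^{-s|\gamma|}$ converges for $s>Q$ by
volume growth, and diverges at $s=Q$ by (F3). So the existence of an equivariant
isometric embedding implies $\delta(\rho)=Q$.

Assume (a). If $\delta(\rho)\leq Q$, then Propositions~\ref{prop:factor-a}
and~\ref{prop:criterion} give an equivariant isometric embedding, and hence
$\delta(\rho)=Q$. This proves the theorem in case (a).

\textbf{Step (2).} Assume (b), and suppose that $\delta(\rho)<Q$. Choose $s$
with $\max\{1,\delta(\rho)\}<s<Q$, and let $s':=s/(s-1)$. Then $(Q-1)s'>Q$, so
\[
\sum_\gamma e^{-(Q-1)|\gamma|-\|\gamma\|}
\leq\Bigl(\sum_\gamma e^{-(Q-1)s'|\gamma|}\Bigr)^{1/s'}
\Bigl(\sum_\gamma e^{-s\|\gamma\|}\Bigr)^{1/s}<\infty.
\]
This contradicts Theorem~\ref{thm:mixed}. Hence $\delta(\rho)\geq Q$.

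If equality holds, Propositions~\ref{prop:factor-b} and~\ref{prop:criterion}
give an equivariant isometric embedding whose boundary map agrees with that of
$f$ almost everywhere. By continuity they agree everywhere. By (F2), the
embedding is at bounded distance from $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:harmonic}]
Let $u_0$ be the embedding given by Theorem~\ref{thm:main}. It is a totally
geodesic Riemannian isometric immersion. So it is harmonic and satisfies the
three stated identities.

Let $u$ be another harmonic map as in the statement. The function $d(u,u_0)$
descends to a bounded function on $M$, and it is subharmonic \cite{SY}. By (F3)
it is constant.

Suppose that the constant is positive. At a point $x\in X$, choose an
orthonormal basis $(E_i)$. Along the geodesic from $u(x)$ to $u_0(x)$, let $J_i$
be the normal part of the Jacobi field with end values $du(E_i)$ and
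$du_0(E_i)$. The second variation formula, harmonicity and the curvature bound
give
\[
0=\Delta\,d(u,u_0)(x)\geq\sum_i\int\bigl(|J_i'|^2+|J_i|^2\bigr).
\]
So every $du_0(E_i)$ is tangent to that geodesic. This is impossible, since
$du_0$ has rank $n$. Hence $u=u_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bowen}]
For (i), suppose that the limit set $\phi(\bdry X)$ has dimension at most $Q$.
By (F4), $\delta(\rho)\leq Q$. Theorem~\ref{thm:main} then shows that $\phi$ is
the boundary map of an isometric embedding.

For (ii), let $Y$ be the universal cover of $(M,\hat g)$ and let $f$ be the
identity map. In the equality case, the equivariant isometric embedding
$X\to Y$ has image that is both open and closed. It is therefore onto, and it
descends to an isometry of the quotients.
\end{proof}

\begin{remark}[Where $n\geq3$ enters]
The proof of Theorem~\ref{thm:mixed} also works for $X=\HH^2$. The dimension
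enters afterwards, through the inequality $Q>1$. This is used in Step~(3) of
Proposition~\ref{prop:factor-b}, in Step~(3) of
Proposition~\ref{prop:factor-a}, and in the application of H\"older's
inequality above. For $n=2$ the equality statement of Theorem~\ref{thm:main} is
false, as two distinct points of a Teichm\"uller space show.
\end{remark}

\end{document}
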